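\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\Ff}{\mathrm{F}_{4(-20)}}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Quaternionic hyperbolic manifolds do not fiber]
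{Quaternionic and Cayley hyperbolic manifolds do not fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed manifold modeled on quaternionic hyperbolic
$n$-space, $n\ge 2$, or on the Cayley hyperbolic plane, is never the
total space of a fiber bundle with base and fiber of positive
dimension. This follows from a normal subgroup theorem for lattices
in $\PSp(n,1)$ and $\Ff$: a non-trivial normal subgroup of type
$FP_d$ over $\Q$, where $d$ is half the real dimension of the
symmetric space, has finite index. We also determine, up to finite
covers and homotopy, all fibrations of closed locally symmetric
manifolds of non-compact type whose fundamental group has Kazhdan's
property (T). The proofs apply superrigidity to the homology of the
normal subgroup, with coefficients in a representation of regular
highest weight.
\end{abstract}

\maketitle

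\section{Introduction and statement of results}
\label{sec:intro}

\subsection{}
\label{ss11}

Let $M$ be a closed locally symmetric manifold of non-compact type,
with fundamental group $\Gamma$. We are concerned with the following
problem: {\em can $M$ be the total space of a fiber bundle
$F\to M\to B$, with $F$ and $B$ closed manifolds of positive dimension}?

If $F$ is connected, then $\pi_1(F)$ is an infinite normal subgroup
of infinite index in $\Gamma$, and it has a finite classifying space
(see Lemma~\ref{lem:asph}). For irreducible $M$ of rank at least two,
the normal subgroup theorem of Margulis \cite{Ma} therefore gives a
negative answer. In rank one, $M$ is modeled on a real, complex or
quaternionic hyperbolic space, or on the Cayley hyperbolic plane.
The group $\Gamma$ is then word hyperbolic, and has uncountably many
normal subgroups \cite{De, Ol}.

\subsection{}
\label{ss12}

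The first two rank one families have received much attention.
Closed hyperbolic $3$-manifolds virtually fiber over the circle, by
Agol \cite{Ag}, and some cusped hyperbolic $5$-manifolds fiber, by
Italiano, Martelli and Migliorini \cite{IMM}. Whether a closed
hyperbolic $4$-manifold can be a surface bundle over a surface is a
well-known question, discussed in \cite{Re}. The same question for
complex hyperbolic surfaces was answered in the negative by Kapovich
\cite{Ka} and Hillman \cite{Hi}. Koziarz and Mok \cite{KM} proved
that every holomorphic submersion between compact ball quotients is
a covering map.

For the other two families there are two standard obstructions.
The Euler characteristic of $M$ is non-zero, so $F$ and $B$ have even
dimension. The group $\Gamma$ has property (T), so $B$ is not a
surface. We know of no earlier result that excludes the remaining
dimensions. Our first theorem settles the problem for both families.

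\begin{thm}
\label{thm:fiber}
Let $M$ be a connected, complete manifold of finite volume, locally
isometric to quaternionic hyperbolic $n$-space, $n\ge 2$, or to the
Cayley hyperbolic plane.
\begin{enumerate}
\item \label{a1}
Let $F\to E\to B$ be a fibration of connected spaces, with $E$
homotopy equivalent to $M$. Suppose $F$ has the homotopy type of a
finite CW-complex, and $B$ that of a finite-dimensional one.
Then $F$ or $B$ is contractible.
\item \label{a2}
No closed manifold homotopy equivalent to $M$ is the total space of
a topological fiber bundle whose base and fiber are closed manifolds
of positive dimension.
\end{enumerate}
\end{thm}

\subsection{}
\label{ss13}

The isometry groups of the two symmetric spaces are $\PSp(n,1)$ and
$\Ff$. Theorem~\ref{thm:fiber} comes from a finiteness statement about
their lattices. A group $N$ is of type $FP_k(\Q)$ if the trivial
$\Q N$-module $\Q$ has a projective resolution whose terms of degree
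at most $k$ are finitely generated. This holds when $N$ has a
classifying space with finite $k$-skeleton. The property passes to
subgroups of finite index, and it implies that
$H_{\le k}(N,W)=\bigoplus_{q\le k}H_q(N,W)$ is finite-dimensional for
every finite-dimensional $\C N$-module $W$; see \cite[Ch.~VIII]{Br}.

\begin{thm}
\label{thm:normal}
Let $\Gamma$ be a lattice in $\PSp(n,1)$, $n\ge 2$, or in $\Ff$.
Set $d=2n$ in the first case, and $d=8$ in the second. Then every
non-trivial normal subgroup of $\Gamma$ of type $FP_d(\Q)$ has finite
index.
\end{thm}

Thus the normal subgroup theorem, which fails for these lattices,
does hold for subgroups of finite type. The lattice need not be
cocompact.

The closest general results that we know use $\ell^2$-Betti numbers;
see L\"uck \cite[Ch.~7]{Lu}, Gaboriau \cite{Ga}, and Sauer and Thom
\cite{ST}. They rule out normal subgroups of infinite index whose
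$\ell^2$-Betti numbers vanish below degree $d$ and are finite in
degree $d$. The fundamental group of a closed fiber would never be of
this kind: since $\chi(F)\ne 0$, it would have a non-zero
$\ell^2$-Betti number in some degree at most $\frac12\dim F<d$.

\subsection{}
\label{ss14}

We use finite-dimensional coefficients instead. Let $G$ be a
non-trivial connected semisimple Lie group, with trivial center and
no compact factors, and let $K$ be a maximal compact subgroup.
We say that $G$ has {\em equal rank}\/ if $\rank G=\rank K$, where
$\rank$ is the dimension of a Cartan subalgebra. In that case, $G/K$
has even dimension $2d$. Examples are the groups in
Theorem~\ref{thm:normal}, their products, the groups $\PU(n,1)$, and
the groups of orientation-preserving isometries of even-dimensional
real hyperbolic spaces.

Denote by $W_G$ the irreducible complex representation of $G$ whose
highest weight is the sum of the positive roots. This weight is
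regular, and $W_G$ is isomorphic to its dual.

\begin{thm}
\label{thm:linear}
Let $\Gamma$ be a torsion-free cocompact lattice in a group $G$ of
equal rank, with $\dim G/K=2d$. Let $N$ be a normal subgroup of
infinite index in $\Gamma$. Then at least one of the following holds:
\begin{enumerate}
\item \label{c1}
$\dim_{\C} H_{\le d}(N,W_G)=\infty$.
\item \label{c2}
For some $q<d$, the space $H_q(N,W_G)$ is finite-dimensional, and the
representation of $\Gamma/N$ on it has infinite image.
\end{enumerate}
\end{thm}

For the groups of Theorem~\ref{thm:normal} and $N\ne 1$, the
superrigidity theorems of Corlette \cite{Co} and Gromov--Schoen
\cite{GS} exclude the second alternative.

The technique of detecting infinite-dimensional homology in a cover
through the Euler characteristic, or the twisted homology, of the base
is due to Milnor \cite{Mi} for infinite cyclic covers. For free abelian
covers, see Dwyer and Fried \cite{DF}, and Dimca, Papadima and Suciu
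\cite[Theorem~B]{DPS}. Poincar\'e duality was used by Hillman and
Kochloukova \cite{HK} to draw conclusions from finiteness up to the
middle dimension only. In our setting the deck group is arbitrary, and
we control it by the vanishing theorems for regular weights
\cite{VZ, LS, Sa}.

\subsection{}
\label{ss15}

Together with the theorem of Margulis, Theorem~\ref{thm:linear} also
handles reducible manifolds. The hypothesis on the factors below says
exactly that $\pi_1(M)$ has property (T).

\begin{thm}
\label{thm:kazhdan}
Let $M$ be a closed, connected, locally symmetric manifold of
non-compact type, whose universal cover has no real or complex
hyperbolic factor. Let $F\to M\to B$ be a fiber bundle of closed
connected manifolds. Then some finite cover $M'$ of $M$ is a
Riemannian product $M_1\times M_2$, with
$\pi_1(F)\cap \pi_1(M')=\pi_1(M_1)$. Moreover, $M_1$ and $M_2$ are
homotopy equivalent to finite covers of $F$ and $B$, respectively.
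\end{thm}

We do not decide the fibering problem for real or complex hyperbolic
manifolds; for these our method yields only Corollary~\ref{cor:real}.
Nor do we claim that the degree $d$ in Theorem~\ref{thm:normal} is
optimal.

Section~\ref{sec:covers} contains the homological arguments, and
Section~\ref{sec:lattices} the input from the theory of lattices.
Theorems~\ref{thm:linear} and~\ref{thm:normal} are proved in
Section~\ref{sec:normal}, and Theorems~\ref{thm:fiber}
and~\ref{thm:kazhdan} in Section~\ref{sec:fib}.

\section{Twisted homology of infinite covers}
\label{sec:covers}

No Lie theory is used in this section.

\subsection{}
\label{ss21}

Consider an exact sequence of groups
\[
1\longrightarrow N\longrightarrow \Gamma\longrightarrow Q
\longrightarrow 1,
\]
and a $\C\Gamma$-module $W$. The group $\Gamma$ acts on the pair
$(N,W)$, and the induced action on $H_*(N,W)$ factors through $Q$.
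The first lemma transfers vanishing from $\Gamma$ to $N$.

\begin{lemma}
\label{lem:transfer}
Let $d\ge 1$. Assume that, for every $q<d$:
\begin{enumerate}
\item \label{t1}
$H_q(\Gamma',W)=0$ for all subgroups $\Gamma'$ of finite index in
$\Gamma$;
\item \label{t2}
the action of $Q$ on $H_q(N,W)$ factors through a finite group.
\end{enumerate}
Then $H_q(N,W)=0$ for all $q<d$.
\end{lemma}

\begin{proof}
Otherwise, let $q<d$ be the least degree with $H_q(N,W)\ne 0$.
Let $Q'$ be the kernel of the action of $Q$ on this space, and let
$\Gamma'$ be its preimage in $\Gamma$. By \eqref{t2}, $\Gamma'$ has
finite index. In the Hochschild--Serre spectral sequence
\[
E^2_{st}=H_s(Q',H_t(N,W))\Rightarrow H_{s+t}(\Gamma',W),
\]
the rows $t<q$ vanish. Hence
\[
H_q(\Gamma',W)\cong E^2_{0q}=H_q(N,W)_{Q'}=H_q(N,W)\ne 0,
\]
contrary to \eqref{t1}.
\end{proof}

\subsection{}
\label{ss22}

Now let $M$ be a compact, connected, oriented smooth manifold of
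dimension $2d$, possibly with boundary. Let $W$ be a non-zero local
system of finite-dimensional complex vector spaces on $M$, isomorphic
to its dual $W^*$. Let $\hM\to M$ be a connected regular cover, with
deck group $Q$. We also write $W$ for the pull-back to $\hM$.

Triangulate $M$, and lift the triangulation. The twisted chain complex
$C=C_{\bullet}(\hM,W)$ is a bounded complex of finitely generated free
$\C Q$-modules, and $\C\otimes_{\C Q}C=C_{\bullet}(M,W)$.

\begin{prop}
\label{prop:duality}
Assume that $Q$ is infinite, that $H_q(\hM,W)=0$ for $q<d$, and that
$H_d(\hM,W)$ is finite-dimensional. Then inclusion induces isomorphisms
\[
H_q(\partial \hM,W)\cong H_q(\hM,W),\qquad \text{for all } q\ge d.
\]
\end{prop}

\begin{proof}
Composing with the map $\C Q\to\C$ that reads off the coefficient of
the identity, we identify $\Hom_{\C Q}(C,\C Q)$ with the complex of
linear forms on $C$ supported on finitely many simplices. Its cohomology
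is therefore $H^*_c(\hM,W^*)$.

The complex $C$ is exact below degree $d$. Writing $Z_d$ for its module
of $d$-cycles, we get an exact sequence
\[
0\to Z_d\to C_d\to C_{d-1}\to\cdots\to C_0\to 0,
\]
which splits, because the $C_q$ are free. So $C$ is the direct sum of
a contractible complex and the complex
$\cdots\to C_{d+1}\to Z_d\to 0$. It follows that
\[
H^k_c(\hM,W^*)=0\ \text{ for } k<d,\qquad
H^d_c(\hM,W^*)=\Hom_{\C Q}\big(H_d(\hM,W),\C Q\big).
\]

The last group is zero as well. Indeed, the image of such a homomorphism
is a finite-dimensional submodule of $\C Q$. The union of the supports
of its elements is a finite subset of $Q$, invariant under translation,
and so it is empty.

Poincar\'e--Lefschetz duality for the oriented manifold $\hM$ now gives
\[
H_q(\hM,\partial\hM;W)\cong H_c^{2d-q}(\hM,W)\cong
H_c^{2d-q}(\hM,W^*)=0,
\]
for all $q\ge d$. The homology sequence of the pair
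$(\hM,\partial\hM)$ completes the proof.
\end{proof}

\begin{lemma}
\label{lem:euler}
If $H_q(\hM,W)=0$ for all $q$, then $\chi(M)=0$.
\end{lemma}

\begin{proof}
A bounded acyclic complex of free modules is contractible. Thus
$\C\otimes_{\C Q}C=C_{\bullet}(M,W)$ is acyclic, and its Euler
characteristic, which equals $\chi(M)\cdot\dim W$, is zero.
\end{proof}

\subsection{}
\label{ss23}

To deal with cusps, we need the group version of a theorem of Dixmier
\cite{Di} on nilpotent Lie algebras. A finite-dimensional module is
called {\em unipotent}\/ if it has a filtration by submodules, with
trivial action on the successive quotients.

\begin{lemma}
\label{lem:nil}
Let $\Lambda$ be a finitely generated, torsion-free nilpotent group of
Hirsch length $h$, and let $W$ be a non-zero unipotent
$\C\Lambda$-module. Then $H_q(\Lambda,W)\ne 0$ if and only if
$0\le q\le h$.
\end{lemma}

\begin{proof}
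We use induction on $h$, the case $h=0$ being clear. If $h>0$, choose
an epimorphism $\Lambda\to\Z$. Its kernel $\Lambda'$ is a group of the
same kind, of Hirsch length $h-1$. Let $t\in\Lambda$ map to a generator
of $\Z$.

We claim that $t$ acts unipotently on the finite-dimensional spaces
$V_q=H_q(\Lambda',W)$. By the long exact sequences attached to a
filtration of $W$, it suffices to treat the case $W=\C$. Intersecting
$\Lambda'$ with a central series of $\Lambda$, we obtain a central
series of $\Lambda'$ on whose factors $t$ acts trivially. The claim
follows by induction on its length, from the Hochschild--Serre spectral
sequences of the successive central extensions.

Consequently, $t-1$ has non-zero kernel and cokernel on $V_q$ whenever
$V_q\ne 0$, that is, for $0\le q\le h-1$. The Wang sequence
\[
0\to \coker(t-1\mid V_q)\to H_q(\Lambda,W)\to
\ker(t-1\mid V_{q-1})\to 0
\]
then proves the statement for $\Lambda$.
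\end{proof}

\section{Vanishing and superrigidity for lattices}
\label{sec:lattices}

Here we state the known theorems on which our proofs rest, and put
superrigidity in the form that we need.

\subsection{}
\label{ss31}

Let $G$ be connected and semisimple, with trivial center and no compact
factors, and let $\Gamma\subset G$ be a lattice. Then $\Gamma$ is
finitely generated and virtually torsion-free. By the Borel density
theorem \cite[Ch.~V]{Ra}, the centralizer of any lattice in $G$ is
trivial. A finite subgroup of $G$ normalized by $\Gamma$ is centralized
by a subgroup of finite index in $\Gamma$, so it is trivial, too.

Suppose that $G$ is $\PSp(n,1)$, $n\ge 2$, or $\Ff$. By a theorem of
Kostant, $G$ has property (T). Hence so do $\Gamma$ and its quotients,
and every virtually solvable quotient of $\Gamma$ is finite; see
\cite{BHV}. Moreover, $\Gamma$ is arithmetic, by \cite{Co, GS}. If it is
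not cocompact, it is commensurable with $\mathbf{G}(\Z)$, for some
$\Q$-group $\mathbf{G}$ of $\Q$-rank one with
$\mathbf{G}(\R)^{\circ}=G$. In particular, it has a neat arithmetic
subgroup of finite index.

\begin{theorem}[\cite{Ha, VZ, Sa}]
\label{thm:vanish}
Let $G$ have equal rank, with $\dim G/K=2d$. Let $\Gamma\subset G$ be
either a torsion-free cocompact lattice, or a neat arithmetic subgroup
for some $\Q$-structure on $G$. Then:
\begin{enumerate}
\item \label{v1}
$\chi(\Gamma)\ne 0$.
\item \label{v2}
$H_q(\Gamma,W_G)=0$ for all $q<d$.
\end{enumerate}
\end{theorem}

Part \eqref{v1} follows from the Gauss--Bonnet formula, extended to
arithmetic groups by Harder \cite{Ha}. Since $W_G$ is self-dual, Part
\eqref{v2} is equivalent to the vanishing of $H^q(\Gamma,W_G)$ for
$q<d$, and this holds for every irreducible representation of regular
highest weight.

In the cocompact case, Matsushima's formula \cite[Ch.~VII]{BW}
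expresses this cohomology through the $(\mathfrak g,K)$-cohomology of
irreducible unitary representations. By Vogan and Zuckerman
\cite[\S5]{VZ}, for a regular weight and a group of equal rank only
discrete series contribute, and only in degree $d$. The arithmetic case
is due to Saper \cite[Theorem~5]{Sa}; see also Li and Schwermer
\cite{LS}. The hypotheses of the theorem are inherited by all subgroups
of finite index in $\Gamma$.

\begin{theorem}[Corlette \cite{Co}, Gromov--Schoen \cite{GS}]
\label{thm:super}
Let $\Gamma$ be a lattice in $G=\PSp(n,1)$, $n\ge 2$, or $G=\Ff$.
Let $k$ be a local field of characteristic zero, and let $\mathbf{H}$
be a connected, absolutely simple, adjoint $k$-group. If
$\rho\colon\Gamma\to\mathbf{H}(k)$ has Zariski dense and unbounded image,
then $\rho$ agrees on a subgroup of finite index with a continuous
homomorphism $G\to\mathbf{H}(k)$.
\end{theorem}

The following consequence is standard. We recall how it is derived.

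\begin{corollary}
\label{cor:finite}
Let $\Gamma$ be as in Theorem~\ref{thm:super}, and let $N\ne 1$ be a
normal subgroup. Then every finite-dimensional complex representation of
$\Gamma/N$ has finite image.
\end{corollary}

\begin{proof}
By \S\ref{ss31}, $N$ is infinite. Suppose that
$\Gamma\to\GL_m(\C)$ is trivial on $N$ and has infinite image.
Replacing $\Gamma$ by a subgroup of finite index, and $N$ by its
intersection with that subgroup, we may assume that the Zariski closure
of the image is connected. By property (T), this closure is not
solvable, so it has a simple adjoint quotient $\mathbf{H}$. We view
$\mathbf{H}$ as a split $\Q$-group, in its adjoint representation.
We obtain a Zariski dense homomorphism
$\rho\colon \Gamma\to\mathbf{H}(L)$, trivial on $N$, where
$L\subset\C$ is a finitely generated field.

Some element of $\rho(\Gamma)$ has an eigenvalue $\lambda$ which is not
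a root of unity. Indeed, only finitely many roots of unity have degree
at most $\dim\mathbf{H}$ over $L$. If all eigenvalues were roots of
unity, the trace would take finitely many values on $\rho(\Gamma)$, and
so would be constant on the connected group $\mathbf{H}$. But it is not
constant on a maximal torus.

By \cite[Lemma~4.1]{Ti}, the field $L(\lambda)$ embeds in a local field
$k$ in such a way that $|\lambda|\ne 1$. Then $\rho(\Gamma)$ is Zariski
dense and unbounded in $\mathbf{H}(k)$. The homomorphism
$G\to\mathbf{H}(k)$ given by Theorem~\ref{thm:super} is non-trivial,
hence injective, since $G$ is simple. Thus $\rho$ is injective on a
subgroup of finite index, and cannot be trivial on the infinite
group $N$.
\end{proof}

\section{Normal subgroups of finite type}
\label{sec:normal}

Throughout this section we write $W=W_G$.

\subsection{}
\label{ss41}

We begin with the proof of Theorem~\ref{thm:linear}.
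Set $M=\Gamma\backslash G/K$ and $\hM=N\backslash G/K$. The manifold
$M$ is closed, and it is oriented, since $G$ is connected. As $G/K$ is
contractible, $H_*(\hM,W)=H_*(N,W)$.

Suppose that both alternatives fail. Then $H_{\le d}(N,W)$ is
finite-dimensional, and $\Gamma/N$ acts on $H_q(N,W)$ through a finite
group, for each $q<d$. By Theorem~\ref{thm:vanish}\eqref{v2} and
Lemma~\ref{lem:transfer}, $H_q(N,W)=0$ for $q<d$. Since $\Gamma/N$ is
infinite and $\partial\hM$ is empty, Proposition~\ref{prop:duality}
shows that $H_q(N,W)=0$ for $q\ge d$ as well. Lemma~\ref{lem:euler}
gives $\chi(M)=0$, which contradicts
Theorem~\ref{thm:vanish}\eqref{v1}. \hfill\qed

\begin{example}
\label{ex:product}
The second alternative cannot be omitted. Let
$\Gamma=\Gamma_1\times\Gamma_2$ be a product of two closed hyperbolic
surface groups, so that $d=2$, and let $N=\Gamma_1$. Then
$W=W_1\otimes W_2$, where $W_i$ is the adjoint representation of the
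$i$-th factor. The homology of $N$ is finite-dimensional, and
$H_1(N,W)=H_1(\Gamma_1,W_1)\otimes W_2$ is a non-zero multiple of the
faithful representation $W_2$ of $\Gamma/N$.
\end{example}

\subsection{}
\label{ss42}

Next we prove Theorem~\ref{thm:normal}. Suppose that $N$ is a
non-trivial normal subgroup of type $FP_d(\Q)$, and that $Q=\Gamma/N$
is infinite. Since $N$ is infinite, these assumptions persist when we
replace $\Gamma$ by a subgroup $\Gamma'$ of finite index, and $N$ by
$N\cap\Gamma'$.

If $\Gamma$ is cocompact, we may therefore take it to be torsion-free.
In Theorem~\ref{thm:linear}, alternative \eqref{c1} is excluded by the
finiteness assumption, and alternative \eqref{c2} by
Corollary~\ref{cor:finite}. This is a contradiction.

If $\Gamma$ is not cocompact, we may take it to be neat arithmetic.
Let $M$ be the Borel--Serre compactification \cite{BS73} of
$\Gamma\backslash G/K$. It is a compact, oriented, aspherical manifold
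of dimension $2d$, with boundary. Since $G$ has real rank one and
$\Gamma$ is neat, each component $T$ of $\partial M$ is a nilmanifold,
whose fundamental group $\Lambda$ injects into $\Gamma$ as a lattice in
a unipotent subgroup of $G$. In particular, $W$ is a unipotent
$\C\Lambda$-module. Let $\hM\to M$ be the cover corresponding to $N$.

The space $H_{\le d}(N,W)$ is finite-dimensional. By
Corollary~\ref{cor:finite}, Theorem~\ref{thm:vanish}\eqref{v2} and
Lemma~\ref{lem:transfer}, we have
\begin{equation}
\label{eq:low}
H_q(\hM,W)=0,\qquad\text{for } q<d.
\end{equation}
Proposition~\ref{prop:duality} then gives
\begin{equation}
\label{eq:high}
H_q(\hM,W)\cong H_q(\partial\hM,W),\qquad\text{for } q\ge d.
\end{equation}
In particular, $H_d(\partial\hM,W)$ is finite-dimensional.

Fix $T$ and $\Lambda$ as above. The infinite group $Q$ is not virtually
solvable, so the image of $\Lambda$ has infinite index in $Q$. Thus
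infinitely many components of $\partial\hM$ lie over $T$. They are
permuted transitively by $Q$, and each has twisted homology isomorphic
to $H_*(\Lambda\cap N,W)$. It follows that $H_d(\Lambda\cap N,W)=0$.
By Lemma~\ref{lem:nil}, the Hirsch length of $\Lambda\cap N$ is less
than $d$, and so $H_q(\Lambda\cap N,W)=0$ for all $q\ge d$.

This applies to every boundary component, so the groups in
\eqref{eq:high} vanish. In view of \eqref{eq:low} and
Lemma~\ref{lem:euler}, we get $\chi(\Gamma)=0$, contrary to
Theorem~\ref{thm:vanish}\eqref{v1}. \hfill\qed

\begin{remark}
\label{rem:degree}
The middle degree is a natural threshold for statements of this kind.
Llosa Isenrich and Py \cite{LP} found cocompact lattices in $\PU(n,1)$,
for which $d=n$, with epimorphisms onto $\Z$ whose kernels are of type
$FP_{n-1}(\Q)$, but not of type $FP_n(\Q)$. Their construction is not
available for groups with property (T).
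\end{remark}

\subsection{}
\label{ss43}

For cocompact lattices, the result extends to all semisimple groups
with property (T).

\begin{theorem}
\label{thm:product}
Let $G$ be a connected semisimple Lie group with trivial center and no
compact factors. Assume that each simple factor of real rank one is
$\PSp(n,1)$, for some $n\ge 2$, or $\Ff$. Let $\Gamma\subset G$ be a
cocompact lattice, and let $N$ be a normal subgroup of $\Gamma$ which is
of type $FP_k(\Q)$ for all $k$. Then there is a decomposition
$G=G'\times G''$ such that $\Gamma\cap G'$ and $\Gamma\cap G''$ are
cocompact lattices in $G'$ and $G''$, and $N$ is a subgroup of finite
index in $\Gamma\cap G'$.
\end{theorem}

\begin{proof}
By \cite[Ch.~V]{Ra}, we can write $G=G_1\times\cdots\times G_r$, where
each $\Gamma\cap G_i$ is an irreducible cocompact lattice in $G_i$.
Choose torsion-free subgroups $\Gamma_i$ of finite index in
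$\Gamma\cap G_i$. Let $I$ be the set of indices $i$ such that $N$
projects non-trivially to $G_i$. Put $G'=\prod_{i\in I}G_i$ and
$G''=\prod_{i\notin I}G_i$, so that $N\subset G'$.

Fix $i\in I$, and pick $x\in N$ with non-trivial $i$-th coordinate.
By \S\ref{ss31}, some $\gamma\in\Gamma_i$ does not commute with $x$.
The commutator $[x,\gamma]$ lies in $N\cap G_i$. This group is therefore
non-trivial, and it is normalized by $\Gamma_i$, so it is infinite.
Hence $N\cap\Gamma_i$ is an infinite normal subgroup of $\Gamma_i$.
If $G_i$ has real rank at least two, the normal subgroup theorem
\cite[Ch.~IV]{Ma} says that $N\cap\Gamma_i$ has finite index in
$\Gamma_i$. In that case we shrink $\Gamma_i$, and assume
$\Gamma_i\subset N$.

Let $J\subset I$ be the set of indices for which $G_i$ has real rank
one. If $J$ is empty, we are done. Otherwise, set
$G_J=\prod_{i\in J}G_i$, $\Gamma_J=\prod_{i\in J}\Gamma_i$, and
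$N_J=N\cap\Gamma_J$. The group $G_J$ has equal rank. The subgroup
\[
N_0=N\cap\prod_{i\in I}\Gamma_i
=N_J\times\prod_{i\in I\setminus J}\Gamma_i
\]
has finite index in $N$. Let it act on $W_{G_J}$ through $N_J$. Then
$H_q(N_J,W_{G_J})$ is a direct summand of $H_q(N_0,W_{G_J})$, so it is
finite-dimensional for every $q$.

Consider a finite-dimensional complex representation of $\Gamma_J/N_J$.
By Corollary~\ref{cor:finite}, each $\Gamma_i$ with $i\in J$ has finite
image. These images commute, so the whole image is finite. Thus neither
alternative of Theorem~\ref{thm:linear} holds for $N_J\subset\Gamma_J$,
and $N_J$ must have finite index. Therefore $N_0$, and with it $N$, has
finite index in $\Gamma\cap G'$.
\end{proof}

\section{Fibrations of locally symmetric manifolds}
\label{sec:fib}

It remains to pass from groups to spaces. All spaces below are locally
contractible, and have the homotopy type of CW-complexes.

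\subsection{}
\label{ss51}

The link is the following classical lemma, whose proof goes back to
Borel and Serre \cite{BS50}.

\begin{lemma}
\label{lem:asph}
Let $F\to E\to B$ be a fibration of connected spaces. Assume that $E$ is
aspherical, and that $F$ and $B$ have the homotopy type of
finite-dimensional CW-complexes. Then $F$ and $B$ are aspherical, and
the sequence $1\to\pi_1(F)\to\pi_1(E)\to\pi_1(B)\to 1$ is exact.
\end{lemma}

\begin{proof}
The universal cover $\tE$ fibers over the universal cover $\tB$, and the
fiber $F'$ is a connected covering space of $F$. Fix a field $k$. Let $s$
and $t$ be the largest degrees in which $H_*(\tB,k)$ and $H_*(F',k)$,
respectively, are non-zero. In the Serre spectral sequence, no non-zero
differential enters or leaves the term
$E^2_{st}=H_s(\tB,k)\otimes H_t(F',k)$. So $H_{s+t}(\tE,k)\ne 0$, and
$s=t=0$, because $\tE$ is contractible.

Thus $\tB$ is acyclic over every field, hence over $\Z$. Being simply
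connected, it is contractible. The remaining assertions follow from the
homotopy sequence of the fibration.
\end{proof}

\subsection{}
\label{ss52}

We turn to Theorem~\ref{thm:fiber}. The group
$\Gamma=\pi_1(M)$ is a lattice in $\PSp(n,1)$ or in $\Ff$.

Part \eqref{a1}. By Lemma~\ref{lem:asph}, $N=\pi_1(F)$ is a normal
subgroup of $\Gamma$, and $F$ and $B$ are classifying spaces for $N$ and
$\Gamma/N$. In particular, $N$ is of type $FP_d(\Q)$. If $N$ is trivial,
then $F$ is contractible. If not, $\Gamma/N$ is finite, by
Theorem~\ref{thm:normal}. A finite group with a finite-dimensional
classifying space is trivial, so $B$ is contractible.

Part \eqref{a2}. Suppose $F\to E\to B$ is such a bundle. Replacing $B$
by the finite cover that parametrizes the components of the fibers, we
may assume that $F$ is connected. Closed topological manifolds have the
homotopy type of finite CW-complexes \cite{We}. By Part \eqref{a1}, $F$
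or $B$ is contractible, which is impossible for a closed manifold of
positive dimension. \hfill\qed

\subsection{}
\label{ss53}

To prove Theorem~\ref{thm:kazhdan}, let $G$ be the identity component of
the isometry group of the universal cover of $M$. Put
$\Gamma=\pi_1(M)\cap G$ and $N=\pi_1(F)\cap \Gamma$. By
Lemma~\ref{lem:asph}, $N$ is normal in $\Gamma$ and has a finite
classifying space, so Theorem~\ref{thm:product} applies.

With the notation of that theorem, $N$ is a torsion-free cocompact
lattice in $G'$, and $\Gamma''=\Gamma\cap G''$ is one in $G''$. Let
$M_1$ and $M_2$ be the corresponding locally symmetric manifolds. Then
$M'=M_1\times M_2$ is a finite cover of $M$, with fundamental group
$N\times\Gamma''$, and $\pi_1(F)\cap\pi_1(M')=N$. Thus $N$ has finite
index in $\pi_1(F)$, and $\Gamma''$ maps isomorphically onto a subgroup
of finite index in $\pi_1(B)$. Since $F$, $B$, $M_1$ and $M_2$ are all
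aspherical, the last assertion of the theorem follows. \hfill\qed

\subsection{}
\label{ss54}

Without superrigidity, Theorem~\ref{thm:linear} still restricts the base
of a fibration.

\begin{corollary}
\label{cor:real}
Let $M$ be a closed, connected, locally symmetric manifold of
non-compact type with $\chi(M)\ne 0$, for instance a real hyperbolic
manifold of even dimension. Let $F\to M\to B$ be a fiber bundle of closed
connected manifolds, with $\dim B>0$. Then $\pi_1(B)$ has a
finite-dimensional complex representation with infinite image.
\end{corollary}

\begin{proof}
Define $G$, $\Gamma$ and $N$ as in \S\ref{ss53}. The condition
$\chi(M)\ne 0$ means that $G$ has equal rank. The closed aspherical
manifold $B$ has infinite fundamental group, so $N$ has infinite index
in $\Gamma$. As $N$ has a finite classifying space, alternative
\eqref{c2} of Theorem~\ref{thm:linear} holds. It gives a representation
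of $\Gamma/N$ with infinite image, which we induce from this subgroup of
finite index to $\pi_1(B)$.
\end{proof}

\end{document}
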